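\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Ad}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\title{On Igusa's Poisson formula and terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Igusa proposed his conjecture on exponential sums in order to prove a Poisson formula, which equates the Eisenstein--Siegel series of a polynomial with a sum of Tamagawa integrals over its fibres. We give a necessary and sufficient condition for this formula, for every polynomial over a number field, without using the conjecture. For a weighted homogeneous polynomial whose critical locus has codimension at least five, the formula holds if and only if the associated hypersurface has terminal singularities. The main ingredient is that the $L^1$-norm of the exponential sums modulo higher prime powers determines the minimal log discrepancy. We also prove the conjecture of Nguyen and Yasuda on the weights of isolated singularities.
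\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $K$ be a number field with ring of adeles $\Ad$, and let $\psi=\prod_v\psi_v$ be a non-trivial character of $\Ad/K$. We use self-dual Haar measures. Let $f\in K[x_1,\dots,x_n]$ be non-constant, with critical locus $C_f$. The smooth locus $U_c$ of the fibre $X_c=f^{-1}(c)$ carries the gauge form $\theta_c=dx/df$.

A \emph{test function} is a product $\Phi=\prod_v\Phi_v$, where $\Phi_v\in C_c^\infty(K_v^n)$ is the characteristic function of $\cO_v^n$ for almost all $v$. For $c\in K$ and $\xi\in\Ad$, we put
\[
F_\Phi(c)=\prod_v\int_{U_c(K_v)}\Phi_v\,|\theta_c|_v,\qquad
F^*_\Phi(\xi)=\int_{\Ad^n}\Phi(x)\psi(\xi f(x))\,|dx|.
\]
We say that \emph{the Poisson formula holds for $f$} if
\begin{equation}\label{poisson}
\sum_{c\in K}F_\Phi(c)=\sum_{\xi\in K}F^*_\Phi(\xi)
\end{equation}
for all test functions, with all integrals, products and series converging absolutely. The right-hand side is the \emph{Eisenstein--Siegel series}. It is the sum of the main terms that the circle method attaches to all rational points $\xi$. For quadratic forms, \eqref{poisson} is one half of Weil's proof of the Siegel formula \cite{Weil}.

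Igusa extended \eqref{poisson} to forms of higher degree in \cite[Chapter IV]{Igusa}, as a step towards a local-global principle. He assumed that $X_0$ is normal and that, for some $\sigma>2$ and almost all $v$,
\begin{equation}\label{C2}
\Big|\int_{\cO_v^n}\psi_v(zf(x))\,|dx|\Big|\le\max(1,|z|_v)^{-\sigma}\qquad(z\in K_v).
\end{equation}
His conjecture on exponential sums was designed to supply \eqref{C2} when the non-trivial numerical data $(N_i,\nu_i)$ of an embedded resolution satisfy $\nu_i>2N_i$. The conjecture is known for non-rational singularities \cite{CMN}, but there the exponent is at most $1$. Recently, Nguyen and Yasuda \cite{NY} proved it for weighted homogeneous polynomials with isolated singularities under a condition on the weights. They reduced the removal of this condition to a conjectural inequality.

In this paper we study the question behind the conjecture: for which polynomials does \eqref{poisson} hold?

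\subsection{Main results}
Let $L$ be a finite extension of $\QQ_p$ containing $K$, with $p$ large and with residue field of cardinality $q$. For an additive character $\psi_L$ of conductor $0$, we set
\[
E_L(z)=\int_{\cO_L^n}\psi_L(zf(x))\,|dx|,\qquad
S_L=\int_{|z|=q}|E_L(z)|\,|dz|,\qquad
R_L=\int_{|z|\ge q^2}|E_L(z)|\,|dz|.
\]
Thus $S_L$ involves only sums over the residue field, while $R_L$ collects all the sums to which Igusa's conjecture refers. Terminal varieties are understood to be normal, and they may be smooth.

\begin{maintheorem}\label{m1}
For a non-constant $f\in K[x_1,\dots,x_n]$, the following are equivalent.
\begin{enumerate}
\item The Poisson formula holds for $f$.
\item The Eisenstein--Siegel series converges absolutely for every test function.
\item The fibre $X_c$ is terminal for every $c\in\overline K$, and the series $\sum_vS_{K_v}$, taken over the places of large residue characteristic, converges.
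\end{enumerate}
\end{maintheorem}

Suppose that the top degree form of $f$ has a critical locus of codimension $s$. Then Katz's bound \cite{Katz} gives $E_L(z)=O(q^{-s/2})$ for $|z|=q$. Hence $\sum_vS_{K_v}$ converges if $s\ge5$, and in this case the Poisson formula is equivalent to the terminality of the fibres.

Now let $f$ be weighted homogeneous of degree $d$ for positive integer weights $w_1,\dots,w_n$. We put $|w|=\sum_iw_i$ and $\rho_i=w_i/d$. For each integer $M\ge1$, we define
\begin{equation}\label{muM}
\mu_M=\sum_{i=1}^n\lceil\rho_iM\rceil-M-\epsilon_M,\qquad
\epsilon_M=\begin{cases}1&\text{if no $\rho_iM$ is an integer},\\0&\text{otherwise}.\end{cases}
\end{equation}

\begin{maintheorem}\label{m2}
Let $f$ be weighted homogeneous with $H^3(X_1(\CC),\QQ)=0$. This holds, for instance, if $C_f$ has codimension at least $5$ in $\Aff^n$.
\begin{enumerate}
\item The Poisson formula holds for $f$ if and only if $X_0$ is terminal. In this case it also holds when $\Phi_v$ is a Schwartz function at the infinite places.
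\item If $C_f=\{0\}$ and $n\ge5$, then the Poisson formula holds for $f$ if and only if $\mu_M\ge2$ for $1\le M\le d$.
\end{enumerate}
\end{maintheorem}

In particular, the intended application of Igusa's conjecture holds unconditionally, and under a weaker hypothesis.

\begin{cor}\label{igusacor}
Let $f$ be weighted homogeneous. The Poisson formula holds for $f$ in each of the following cases.
\begin{enumerate}
\item On a resolution as in Subsection \ref{res}, every component lying over $C_f$ satisfies $\nu_i\ge N_i+3$. This is implied by Igusa's condition $\nu_i>2N_i$.
\item $C_f=\{0\}$ and $|w|>2d$.
\end{enumerate}
\end{cor}

\begin{example}
For a non-singular form of degree $d\geq2$ in $n\ge5$ variables, the criterion reads $n\ge d+2$, whereas \eqref{C2} requires $n>2d$. So the Poisson formula holds well beyond the range where \eqref{C2} is true.

The hypothesis on $H^3$ cannot be dropped. The quadric $x_1x_2-x_3x_4=0$ is terminal, but it has $S_L=(q-1)q^{-2}$, so its Eisenstein--Siegel series diverges.
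\end{example}

Both theorems rest on a local result. Let $\mld(f)$ be the minimal log discrepancy of the fibres of $f$ along $C_f$, defined in Subsection \ref{mldsec}.

\begin{maintheorem}\label{m3}
Suppose that $C_f\neq\emptyset$ and put $\mu=\mld(f)$. There are a constant $C$ and a finite extension $K'/K$ such that the following hold when $p$ is large enough.
\begin{enumerate}
\item If $\mu\ge1$, then $R_L\le Cq^{\frac12-\mu}$ for every $L$.
\item If $L$ contains $K'$, then $R_L\ge C^{-1}q^{-\max(\mu,0)}$.
\end{enumerate}
\end{maintheorem}

Since $\mu$ is an integer when it is finite, these bounds determine $\mu$ whenever $\mu\ge1$. Both exponents are attained (Example \ref{sharp}). Finally, Theorem \ref{weights} proves the inequality conjectured at the end of \cite{NY}.

We do not prove Igusa's conjecture in general, and we obtain no new case of the local-global principle. The latter requires estimates on the minor arcs. Over $\QQ$, the available estimates for general forms need a number of variables exponential in the degree \cite{Birch,DW}; see \cite{FY} for the weighted case.

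\subsection{Related works}
The passage from local estimates to \eqref{poisson} is due to Weil \cite{Weil} and Igusa \cite{Igusa}. Lemma \ref{oneplace} is essentially Igusa's, and we include its proof because we allow arbitrary critical values.

Aizenbud and Avni \cite{AA} related rational singularities to the continuity of $p$-adic densities. The work closest to Main Theorem \ref{m3} is that of Cluckers, Glazer and Hendel \cite{CGH}. They characterize flat morphisms whose fibres have rational or terminal singularities by uniform estimates for the number of points modulo $p^m$. Such estimates control integrals of $E_L(z)\psi_L(-zc)$, whereas \eqref{poisson} requires the integral of $|E_L|$. We show that taking absolute values costs at most a factor $q^{1/2}$.

The local computation follows Denef's method \cite{Denef}. The link with terminal singularities is the inversion of adjunction of Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY}. The numerical criterion \eqref{muM} is of the type introduced by Reid \cite{Reid}.

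\subsection{The strategy and outline of the paper}
The Eisenstein--Siegel series converges absolutely when $\prod_v(1+S_{K_v}+R_{K_v})$ does. A pointwise bound such as \eqref{C2} is governed by the ratios $\nu_i/N_i$ and by cancellation between divisors. After integration over $z$, only the differences $\nu_i-N_i$ matter. A crepant divisor forces $R_{K_v}\gg q_v^{-1}$ on a set of places of positive density. In the terminal case, a single Gauss sum gives $R_{K_v}\ll q_v^{-3/2}$.

Section \ref{prelim} fixes the notation. Main Theorem \ref{m3} is proved in Section \ref{local}, and Main Theorem \ref{m1} in Section \ref{global}. Section \ref{weighted} treats weighted homogeneous polynomials.

\section{Settings and preliminaries}\label{prelim}

\subsection{Basic notations}
For $L$ as above, we write $\cO$, $\varpi$, $k$ and $\ord$ for its ring of integers, a uniformizer, its residue field and its valuation. A bar denotes reduction modulo $\varpi$. Unless stated otherwise, implied constants and the meaning of ``$p$ large'' depend only on $f$. Since $E_L=1$ on $\cO$, we have
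\begin{equation}\label{L1}
\int_L|E_L(z)|\,|dz|=1+S_L+R_L .
\end{equation}
We will use the classical bound for Gauss sums. If $\Psi$ is a non-trivial additive character of $k$ and $N\ge1$ is prime to $p$, then
\begin{equation}\label{gauss}
\Big|\sum_{\lambda\in k^\times}\Psi(\lambda^N)\Big|\le N\sqrt q .
\end{equation}

\subsection{Minimal log discrepancies}\label{mldsec}
Let $G$ be a prime divisor over $\Aff^n_{\overline K}$ whose centre lies in $C_f$. Then $f$ takes a constant value $c$ on this centre. We put $N_G=\ord_G(f-c)$ and write $\nu_G$ for the log discrepancy of $G$ over $\Aff^n$. Note that $N_G\ge2$. We define
\[
\mld(f)=\inf_G(\nu_G-N_G)\in\ZZ\cup\{\pm\infty\}.
\]
For a critical value $c$, let $s_c$ be the codimension of $C_f\cap X_c$ in $\Aff^n$.

\begin{lem}\label{mldlem}
\begin{enumerate}
\item For each critical value $c$, some $G$ centred in $C_f\cap X_c$ satisfies $\nu_G-N_G\le s_c-2$.
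\item We have $\mld(f)\ge2$ if and only if every fibre of $f$ is terminal.
\end{enumerate}
\end{lem}

\begin{proof}
The order of vanishing along a component of $C_f\cap X_c$ of codimension $s_c$ has $\nu_G=s_c$ and $N_G\ge2$. This gives (1).

Under either condition in (2), every fibre is normal; for the first condition, this follows from (1) and Serre's criterion. Inversion of adjunction \cite{EMY} states that, for a normal divisor $X$ in a smooth variety $V$ and a proper closed subset $W\subset X$, the minimal log discrepancies of $(V,X)$ and of $X$ along $W$ coincide. We take $X=X_c$ and let $W$ be its singular locus. Since $X_c$ is Gorenstein, its log discrepancies are integers. Hence it is terminal exactly when those over $W$ are at least $2$.
\end{proof}

\subsection{Resolutions with good reduction}\label{res}
Let $c$ be a critical value. By Hironaka's theorem, there is a log resolution $\pi:Y\to\Aff^n$ of $X_c$ over $K(c)$, with smooth components, such that:
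\begin{itemize}
\item $\pi$ is an isomorphism outside $C_f\cap X_c$;
\item $\pi^{-1}(C_f\cap X_c)$ is a union of components $D_i$ of $\pi^{-1}(X_c)$.
\end{itemize}
We denote the numerical data of $D_i$ by $(N_i,\nu_i)$, so that $\nu_i-N_i\ge\mld(f)$. If $\mld(f)\ge1$, then $X_c$ is normal. The remaining components then form the strict transform $D_0$, which is smooth and has data $(1,1)$. If all $\nu_i-N_i$ are non-negative, the usual formula for discrepancies over a normal crossing divisor shows that their minimum is the infimum of $\nu_G-N_G$ over the divisors centred in $C_f\cap X_c$.

For $p$ large and $K(c)\subset L$, the resolution has good reduction \cite{Denef}, the prime $p$ divides no $N_i$, and $\overline\pi^{-1}(C_{\overline f}\cap\overline X_c)=\bigcup_{i\neq0}\overline D_i$. Let $\overline y\in\overline Y(k)$ lie on exactly the components indexed by a non-empty set $I$. Its residue disc has coordinates $y\in(\varpi\cO)^n$ in which
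\begin{equation}\label{disc}
(f-c)\circ\pi=u\prod_{i\in I}y_i^{N_i},\qquad |\pi^*dx|=\prod_{i\in I}|y_i|^{\nu_i-1}|dy|.
\end{equation}
We may take $u\in\cO^\times$ to be constant. Indeed, a power series congruent to $1$ modulo $(\varpi,y)$ has an $N_i$-th root, and this root can be absorbed into $y_i$.

\section{Exponential sums and minimal log discrepancies}\label{local}

\subsection{The upper bound}
\begin{proof}[Proof of Main Theorem \ref{m3}(1)]
Let $P\in K[T]$ be the separable polynomial whose roots are the critical values of $f$. By the Nullstellensatz, $\overline P\circ\overline f$ vanishes on $C_{\overline f}$ for $p$ large. By Hensel's lemma, the value of $\overline f$ at a point of $C_{\overline f}(k)$ therefore lifts to a unique root $c\in\cO$ of $P$.

For $|z|\ge q^2$, the non-critical residue classes contribute nothing to $E_L(z)$. Hence
\[
E_L(z)=\sum_c\psi_L(zc)\sum_{\overline y}e_{\overline y}(z).
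\]
Here $c$ runs over the roots of $P$ in $\cO$, the point $\overline y$ runs over $\bigcup_{i\ne0}\overline D_i(k)$ in the resolution of $X_c$, and $e_{\overline y}(z)$ is the integral of $\psi_L(z(f-c)\circ\pi)|\pi^*dx|$ over the disc \eqref{disc}.

Fix $\overline y$ and put $I'=I\setminus\{0\}$, which is non-empty. We decompose the disc according to $a=(\ord y_i)_{i\in I'}\in\ZZ_{\ge1}^{I'}$, and we write $N(a)=\sum a_iN_i$ and $\nu(a)=\sum a_i\nu_i$. Since $\nu_i-N_i\ge\mu\ge1$, we have
\begin{equation}\label{geom}
\sum_aq^{N(a)-\nu(a)}\le2^nq^{-\mu}.
\end{equation}

Suppose first that $0\in I$. Put $g=u\prod_{i\in I'}y_i^{N_i}$. Then
\[
\int_{\varpi\cO}\psi_L(zgy_0)\,|dy_0|
\]
equals $q^{-1}$ if $|zg|\le q$, and it vanishes otherwise. Its integral over $z$ is $|g|^{-1}=q^{N(a)}$. Therefore
\[
\int_L|e_{\overline y}(z)|\,|dz|\le q^{|I|-n}\sum_aq^{N(a)-\nu(a)}.
\]

Suppose now that $0\notin I$. Then
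\[
e_{\overline y}(z)=q^{|I|-n}\sum_aq^{-\nu(a)}\,\Gamma(z\varpi^{N(a)}),\qquad
\Gamma(b)=\int_{(\cO^\times)^I}\psi_L\Big(bu\prod_{i\in I}t_i^{N_i}\Big)|dt|.
\]
Fix $j\in I$ and integrate first over $t_j$. We find that $\Gamma(b)=0$ for $|b|\ge q^2$, because $p\nmid N_j$. By \eqref{gauss}, $|\Gamma(b)|\le N_jq^{-1/2}$ for $|b|=q$. Thus $\int_L|\Gamma(b)|\,|db|\le2N_jq^{1/2}$, and
\[
\int_L|e_{\overline y}(z)|\,|dz|\le2N_jq^{1/2}\,q^{|I|-n}\sum_aq^{N(a)-\nu(a)}.
\]

For each $I$ there are $O(q^{n-|I|})$ points $\overline y$. The assertion now follows from \eqref{geom}.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Main Theorem \ref{m3}(2)]
We choose a divisor $G$ with $\nu_G-N_G=\mu$ if $\mu$ is finite, and with $\nu_G-N_G\le-1$ otherwise. Let $c$ be the corresponding critical value, and write $N=N_G$ and $\nu=\nu_G$. By Lemma \ref{mldlem}(1),
\begin{equation}\label{choice}
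\nu-N\le\min\{\max(\mu,0),\,s_c-2\}.
\end{equation}
Let $K'$ be a number field containing $K(c)$ over which $G$ is a geometrically irreducible component of a log resolution of $X_c$. Suppose that $K'\subset L$.

For $m\ge1$, orthogonality of characters gives
\[
V_m:=q^m\vol\{x\in\cO^n:\ord(f(x)-c)\ge m\}=\int_{|z|\le q^m}E_L(z)\psi_L(-zc)\,|dz|.
\]
Hence $R_L\ge V_N-V_1$. By Hensel's lemma, each smooth point of $\overline X_c(k)$ contributes $q^{1-n}$ to both $V_N$ and $V_1$. The singular points contribute $O(q^{1-s_c})$ to $V_1$.

By the Lang--Weil estimate, at least $q^{n-1}/2$ points of $\overline G(k)$ lie on no other component. The residue disc of such a point maps into a singular residue class. On this disc $\ord(f-c)\ge N$, and by \eqref{disc} its image has volume at least $q^{1-n-\nu}/2$. These images are disjoint up to null sets. Therefore
\[
R_L\ge\tfrac14q^{N-\nu}-O(q^{1-s_c}).
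\]
By \eqref{choice}, the right-hand side is at least $\frac18q^{-\max(\mu,0)}$ for $p$ large.
\end{proof}

\section{The Poisson formula}\label{global}

\subsection{Estimates at a single place}
Fix a place $v$ of $K$, with normalized absolute value $|\cdot|$. Put
\[
F_v^*(z)=\int_{K_v^n}\Phi_v(x)\psi_v(zf(x))\,|dx|.
\]
In this subsection, the constants may also depend on $v$ and $\Phi_v$.

\begin{lem}\label{oneplace}
Suppose that $\mld(f)\ge1$ and $\Phi_v\in C_c^\infty(K_v^n)$. Then there is $\delta>0$, depending only on $f$, such that
\[
|F_v^*(z)|\ll\max(1,|z|)^{-1-\delta}.
\]
The measure $f_*(\Phi_v|dx|)$ has a continuous, compactly supported density $F_v$, and
\[
F_v(c)=\int_{U_c(K_v)}\Phi_v|\theta_c|\qquad(c\in K_v),
\]
where the integral converges absolutely.

If $f$ is weighted homogeneous and $v$ is infinite, the same holds for Schwartz functions $\Phi_v$, with rapid decay of $F_v$ in place of compact support.
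\end{lem}

\begin{proof}
Choose $0<\delta\le1$ such that $\nu_i>(1+\delta)N_i$ for all the components $D_i$, $i\ne0$, of the resolutions in Subsection \ref{res}. A partition of unity, applied first on $K_v^n$ and then on the resolutions, reduces us to charts in which
\[
f-c=u\,y_0^{e}\prod_{i\in I'}y_i^{N_i},\qquad
\Phi_v|dx|=\phi(y)\prod_{i\in I'}|y_i|^{\nu_i-1}|dy|.
\]
Here $u\ne0$ is constant, $\phi\in C_c^\infty$, $e\in\{0,1\}$, and $I'\ne\emptyset$ if $e=0$. A non-critical point gives a chart with $e=1$ and $I'=\emptyset$.

If $e=1$, we integrate first over $y_0$ and use $\int\phi\,\psi_v(by_0)|dy_0|\ll|b|^{-1-\delta}$. If $e=0$, we fix $j\in I'$ and use
\[
\int\phi\,|y_j|^{\nu_j-1}\psi_v(by_j^{N_j})\,|dy_j|\ll|b|^{-1-\delta}.
\]
To see the latter bound, decompose smoothly into shells $|y_j|\asymp r$. By non-stationary phase, each shell contributes
\[
\ll r^{\nu_j}\min\{1,(|b|r^{N_j})^{-2}\}\le|b|^{-1-\delta}r^{\nu_j-(1+\delta)N_j},
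\]
and these terms are summable. In both cases we are left with $|z|^{-1-\delta}$ times a convergent integral of $\prod|y_i|^{\nu_i-1-(1+\delta)N_i}$. This proves the first assertion. At an infinite place, the constant is bounded by a $C^r$-norm of $\Phi_v$ as long as the support stays in a fixed compact set.

Since $F_v^*$ is integrable, the density $F_v$ exists and is continuous. Thus $F_v(c)$ is the limit, as $\varepsilon\to0$, of
\[
\vol\{|t|\le\varepsilon\}^{-1}\int_{|f-c|\le\varepsilon}\Phi_v|dx|.
\]
We compute this limit in charts centred on the fibre over $c$. A chart with $e=0$ contributes $O(\varepsilon^\delta)$. By dominated convergence, a chart with $e=1$ contributes
\[
|u|^{-1}\int_{y_0=0}\phi\prod_{i\in I'}|y_i|^{\nu_i-1-N_i}.
\]
This is the integral of the corresponding piece of $\Phi_v$ against $|\theta_c|$, and it converges absolutely.

Finally, let $f$ be weighted homogeneous and let $\Phi_v$ be a Schwartz function. Write $\lambda\cdot x=(\lambda^{w_i}x_i)_i$. A dyadic partition of unity gives $\Phi_v(x)=\sum_{j\ge0}\Phi_j(2^{-j}\cdot x)$. The $\Phi_j$ are supported in a fixed compact set, and each of their $C^r$-norms decays faster than any power of $2^{-j}$. Let $G_j$ and $G_j^*$ be the density and the oscillatory integral attached to $\Phi_j$. Then
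\[
F_v^*(z)=\sum_j|2|^{j|w|}G_j^*(2^{jd}z),\qquad
F_v(c)=\sum_j|2|^{j(|w|-d)}G_j(2^{-jd}c).
\]
The $G_j$ are supported in a fixed compact set, so all the assertions follow by summation.
\end{proof}

\subsection{Proof of Main Theorem \ref{m1}}
Write $\Ad=K_\infty\times\Ad_{\rm fin}$ and $F_\Phi^*=F_\infty^*F_{\rm fin}^*$. The function $F_{\rm fin}^*$ is invariant under translation by the closure $\widehat{\mathfrak a}$ of some non-zero ideal $\mathfrak a\subset\cO_K$. Each coset $\eta$ of $\widehat{\mathfrak a}$ in $\Ad_{\rm fin}$ meets $K$ in a coset of the lattice $\mathfrak a\subset K_\infty$. Hence
\begin{equation}\label{cosets}
\sum_{\xi\in K}|F_\Phi^*(\xi)|=\sum_{\eta\in\Ad_{\rm fin}/\widehat{\mathfrak a}}|F_{\rm fin}^*(\eta)|\sum_{\xi\in K\cap\eta}|F_\infty^*(\xi)|.
\end{equation}
By monotone convergence,
\begin{equation}\label{product}
\int_{\Ad_{\rm fin}}|F_{\rm fin}^*|=\prod_{v\nmid\infty}\int_{K_v}|F_v^*|.
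\end{equation}
By \eqref{L1}, almost all factors of this product equal $1+S_{K_v}+R_{K_v}$.

The implication (1)$\Rightarrow$(2) is part of the definition.

\emph{Proof of $(2)\Rightarrow(3)$.} We take for $\Phi_v$ the characteristic function of $\cO_v^n$ at every finite place. Let $\Omega\subset K_\infty$ be a compact set meeting every coset of $\mathfrak a$. We choose $\Phi_\infty\ge0$, non-zero and with support so small that $|F_\infty^*|$ is bounded below by a positive constant on $\Omega$. Then the inner sums in \eqref{cosets} are bounded below, so \eqref{product} is finite. Every factor of \eqref{product} is positive, and thus $\sum_v(S_{K_v}+R_{K_v})<\infty$.

Suppose that some fibre is not terminal. Then $\mld(f)\le1$ by Lemma \ref{mldlem}. Main Theorem \ref{m3}(2) gives $R_{K_v}\gg q_v^{-1}$ for almost all $v$ that split completely in $K'$. The sum of $q_v^{-1}$ over these places diverges, which is a contradiction.

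\emph{Proof of $(3)\Rightarrow(1)$.} By Lemma \ref{mldlem}, we have $\mld(f)\ge2$. Hence $R_{K_v}\ll q_v^{-3/2}$ by Main Theorem \ref{m3}(1); if $C_f=\emptyset$, then $R_{K_v}=0$ for almost all $v$. Lemma \ref{oneplace} handles the finitely many remaining places, so \eqref{product} is finite. The same lemma gives
\[
|F_\infty^*(\xi)|\ll\prod_{v\mid\infty}\max(1,|\xi|_v)^{-1-\delta}.
\]
This majorant is integrable, and it changes by a bounded factor under bounded translations. Hence the inner sums in \eqref{cosets} are uniformly bounded. It follows that $F_\Phi^*$ is summable over $K$ and integrable over $\Ad$.

The measure $f_*(\Phi|dx|)$ on $\Ad$ therefore has the continuous density
\[
F(t)=\int_\Ad F_\Phi^*(\xi)\psi(-t\xi)\,|d\xi|=\prod_vF_v(t_v).
\]
The product converges absolutely, because $|F_v(t_v)-1|\le S_{K_v}+R_{K_v}$ for almost all $v$. By Lemma \ref{oneplace}, $F(c)=F_\Phi(c)$ for $c\in K$.

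The function $F$ has compact support in the finite variables and decays rapidly in the infinite ones. So $\sum_{c\in K}F(t+c)$ converges absolutely and locally uniformly to a continuous function on $\Ad/K$. Its Fourier coefficients are the $F_\Phi^*(\xi)$, $\xi\in K$, which are absolutely summable. Evaluating its Fourier series at $t=0$ gives \eqref{poisson}. \qed

\begin{remark}\label{schwartz}
The last implication used the infinite places only through Lemma \ref{oneplace}. For weighted homogeneous $f$, it therefore applies to Schwartz functions as well.
\end{remark}

\section{The case of weighted homogeneous polynomials}\label{weighted}
In this section $f$ is weighted homogeneous of degree $d$. Euler's identity gives $C_f\subset X_0$, and $X_1(\CC)$ is diffeomorphic to the Milnor fibre at the origin. By the theorem of Kato and Matsumoto \cite{KM}, this fibre is $(s-2)$-connected if $C_f$ has codimension $s$. It is contractible if $C_f=\emptyset$.

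\subsection{Sums over the residue field}
\begin{prop}\label{finite}
If $X_0$ is terminal and $H^3(X_1(\CC),\QQ)=0$, then $S_L\ll q^{-3/2}$ for $p$ large.
\end{prop}

\begin{proof}
By Lemma \ref{mldlem}, $C_f$ has codimension at least $4$. So $X_1(\CC)$ is connected and has no rational cohomology in degrees $1,2,3$. By Poincar\'e duality, $H_c^j(X_1)$ has dimension $1$ for $j=2n-2$ and vanishes for $2n-5\le j\le2n-3$.

Put $U=\Aff^n\setminus X_0$. The Wang sequence of the fibration $f:U(\CC)\to\CC^\times$ gives $\dim H^1(U)=1$ and $H^2(U)=H^3(U)=0$. For $j\le2n-2$ we have $H_c^j(X_0)\simeq H_c^{j+1}(U)$. Hence $H_c^j(X_0)$ has dimension $1$ for $j=2n-2$ and vanishes for $j=2n-3$ and $j=2n-4$.

For $p$ large, the reductions of $X_0$ and $X_1$ have the same $\ell$-adic Betti numbers as the complex varieties. Moreover, every fibre $\overline f^{-1}(t)$ with $t\in k^\times$ is geometrically isomorphic to $\overline X_1$. Put $r(t)=\#\overline f^{-1}(t)(k)-q^{n-1}$. Deligne's bound \cite{Deligne}, by which $H_c^j$ has weights at most $j$, gives
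\[
r(0)\ll q^{n-5/2},\qquad r(t)\ll q^{n-3}\quad(t\ne0).
\]
We also have $r(\lambda^dt)=r(t)$ for $\lambda\in k^\times$. Thus, for any non-trivial additive character $\Psi$ of $k$,
\[
\sum_{x\in k^n}\Psi(\overline f(x))=r(0)+\frac1{q-1}\sum_{t\ne0}r(t)\sum_{\lambda\ne0}\Psi(\lambda^dt)\ll q^{n-5/2}
\]
by \eqref{gauss}. So $E_L(z)\ll q^{-5/2}$ for $|z|=q$, and the assertion follows.
\end{proof}

\subsection{Isolated singularities}
From now on we suppose that $C_f=\{0\}$. Each $\partial_if$ is then non-zero and vanishes at the origin, so $0<\rho_i<1$. We take $p$ so large that the origin is the only critical point of $\overline f$ over $\overline k$. For $M\ge1$, put $J_M=\{i:\rho_iM\in\ZZ\}$. Let $f_M$ be the restriction of $f$ to the coordinate subspace indexed by $J_M$.

\begin{lem}\label{exact}
If $\ord z=-M-1$ with $M\ge1$, then
\[
E_L(z)=q^{-\sum_i\lceil\rho_iM\rceil}\int_{\cO^{J_M}}\psi_L(z\varpi^Mf_M(y))\,|dy|.
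\]
The last integral is $1$ if $J_M=\emptyset$, and it is $O(q^{-1/2})$ otherwise.
\end{lem}

\begin{proof}
For $x\in\cO^n\setminus\{0\}$, put $\omega=\min_i\ord(x_i)/\rho_i$. Define $x^0\in k^n\setminus\{0\}$ by letting $x_i^0$ be the residue of $\varpi^{-\rho_i\omega}x_i$ if $\rho_i\omega\in\ZZ$, and $0$ otherwise. If $g\in\cO[x]$ is weighted homogeneous of degree $\kappa d$, then $\ord g(x)\ge\kappa\omega$. Equality holds when $\overline g(x^0)\ne0$.

Let $\Sigma$ be the set of all $x$ with given $\omega<M$ and given $x^0$. Choose $j$ with $\partial_j\overline f(x^0)\ne0$. Then $\ord\partial_jf=(1-\rho_j)\omega$ on $\Sigma$, so $l=M-(1-\rho_j)\omega$ is an integer. Since $l-\rho_j\omega=M-\omega>0$, the substitutions $x_j\mapsto x_j+\varpi^lt$ with $t\in\cO$ preserve $\Sigma$.

In the Taylor expansion of $f$ in $t$, the linear coefficient has order exactly $M$. For $s\ge2$, the coefficient of $t^s$ has order at least
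\[
sl+(1-s\rho_j)\omega=\omega+s(M-\omega)>M.
\]
Averaging over $t$ shows that $\Sigma$ contributes nothing to $E_L(z)$.

On the remaining set we write $x_i=\varpi^{\lceil\rho_iM\rceil}y_i$ with $y_i\in\cO$. There $f(x)\equiv\varpi^Mf_M(y)$ modulo $\varpi^{M+1}$, which gives the formula.

Suppose that $J_M\ne\emptyset$. Some $\partial_j\overline f$ is non-zero on the subspace indexed by $J_M$. This forces $(1-\rho_j)M\in\ZZ$, so $j\in J_M$ and $\overline f_M\ne0$. The zeros of $\overline f_M$ then have density $O(q^{-1})$. On their complement, we average over $y_i\mapsto\lambda^{w_i}y_i$ with $\lambda\in k^\times$ and apply \eqref{gauss}.
\end{proof}

\begin{prop}\label{mldformula}
Put $\mu_*=\min_{1\le M\le d}\mu_M$. Then $\mld(f)\ge1$ if and only if $\mu_*\ge1$. In this case $\mld(f)=\mu_*$.
\end{prop}

\begin{proof}
Suppose that $\mld(f)\ge1$. The monomial valuation with weights $\lceil\rho_iM\rceil$ is centred at the origin and equals $b\ord_G$ for some divisor $G$ and some integer $b\ge1$. It has log discrepancy $\sum_i\lceil\rho_iM\rceil$, and its value on $f$ is at least $M+\epsilon_M$. Hence $\mu_M\ge b(\nu_G-N_G)\ge\mld(f)$.

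Conversely, suppose that $\mu_*\ge1$. We have $\mu_d=|w|-d\ge1$ and $\mu_{M+d}=\mu_M+|w|-d$. By Lemma \ref{exact},
\[
R_L\ll\sum_{M\ge1}q^{\frac12-\mu_M}\ll q^{\frac12-\mu_*}.
\]
Comparing with Main Theorem \ref{m3}(2) as $q\to\infty$, we get $\max(\mld(f),0)\ge\mu_*-\frac12$. By integrality, $\mld(f)\ge\mu_*$.
\end{proof}

\begin{example}\label{sharp}
Let $n\ge3$. By Proposition \ref{mldformula}, both $x_1^2+\dots+x_n^2$ and $x_1^3+\dots+x_{n-1}^3+x_n^2$ have $\mld(f)=n-2$. For the first polynomial, Lemma \ref{exact} gives $R_L\asymp q^{2-n}$. For the second, the term $M=2$ has size $q^{5/2-n}$. So neither exponent in Main Theorem \ref{m3} can be improved.
\end{example}

\subsection{The conjecture of Nguyen and Yasuda}
The arguments of this subsection apply to any weighted homogeneous $f\in\CC[x_1,\dots,x_n]$ with $C_f=\{0\}$. The following matching lemma is a variant of one used in \cite{NY}. We write $\{t\}$ for the fractional part of $t$.

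\begin{lem}\label{hall}
For every real $y>0$ there is an injection
\[
\tau_y:\{i:\rho_iy\in\ZZ\}\longrightarrow\{j:(1-\rho_j)y\in\ZZ\}
\]
such that $\rho_i\le1-\rho_{\tau_y(i)}$ for all $i$. In particular, $\sum_i\rho_i\le n/2$.
\end{lem}

\begin{proof}
Let $A$ be a non-empty subset of the source. On the coordinate subspace indexed by $A$, the partial derivatives of $f$ have only the origin as a common zero. So at least $|A|$ of them are non-zero on this subspace. Each such $\partial_jf$ contains a non-constant monomial in the variables indexed by $A$. Hence $(1-\rho_j)y\in\ZZ$, and $1-\rho_j\ge\rho_i$ for some $i\in A$. Hall's marriage theorem now gives $\tau_y$. For $y=d$ it is a permutation of all the indices, and summing the inequalities gives the last assertion.
\end{proof}

\begin{thm}\label{weights}
Let $x>0$ be real, and write $x=N+\beta$ with $N\in\ZZ$ and $0<\beta\le1$. Put
\[
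I=\{i:\rho_ix\notin\ZZ\ \text{and}\ (1-\rho_i)x\notin\ZZ\}.
\]
Then
\[
\sum_{i\in I}\{\rho_ix\}\ge\beta\sum_{i\in I}\rho_i .
\]
\end{thm}

\begin{proof}
Put $u_i=\{\rho_iN\}$ and $t_i=\{\rho_ix\}-\beta\rho_i$. Let $i\in I$, so that $u_i+\beta\rho_i\ne1$. If $u_i+\beta\rho_i<1$, then $t_i=u_i\ge0$. Otherwise,
\[
t_i=u_i-1=-\gamma\rho_i,\qquad\text{where }\gamma=(1-u_i)/\rho_i\in(0,\beta).
\]
In the second case $\rho_i(N+\gamma)\in\ZZ$, and we set $j=\tau_{N+\gamma}(i)$. The condition $(1-\rho_j)(N+\gamma)\in\ZZ$ gives $u_j=(1-\rho_j)\gamma$. Therefore
\[
u_j+\beta\rho_j=(1-\rho_j)\gamma+\rho_j\beta\in(\gamma,\beta).
\]
This number is $\{\rho_jx\}$, and it lies strictly between $0$ and $\beta$. Hence $j\in I$, and
\[
t_j=u_j=(1-\rho_j)\gamma\ge\rho_i\gamma=-t_i .
\]
The index $j$ determines $\gamma=u_j/(1-\rho_j)$, and $\tau_{N+\gamma}$ is injective. So distinct negative terms $t_i$ are compensated by distinct positive terms $t_j$. Thus $\sum_{i\in I}t_i\ge0$.
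\end{proof}

For $x=d/e$ with $e$ a positive integer, we have $\beta=d/e+\lfloor1-d/e\rfloor$, and Theorem \ref{weights} is the conjecture stated at the end of \cite{NY}. By the last proposition of that paper, it implies Igusa's conjecture on exponential sums for weighted homogeneous polynomials with isolated singularities.

\subsection{Proof of Main Theorem \ref{m2} and Corollary \ref{igusacor}}
\begin{proof}[Proof of Main Theorem \ref{m2}]
If $C_f$ has codimension at least $5$, then $X_1(\CC)$ is $3$-connected, so the hypothesis on $H^3$ holds. All fibres other than $X_0$ are smooth. Item (1) therefore follows from Main Theorem \ref{m1}, Proposition \ref{finite} and Remark \ref{schwartz}. Item (2) follows from item (1), Lemma \ref{mldlem}(2) and Proposition \ref{mldformula}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{igusacor}]
In case (1), we have $\mld(f)\ge3$ by Subsection \ref{res}. By Lemma \ref{mldlem}, $X_0$ is terminal and $C_f$ has codimension at least $5$. So Main Theorem \ref{m2}(1) applies. Since $N_i\ge2$, the condition $\nu_i>2N_i$ implies $\nu_i\ge N_i+3$.

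In case (2), Lemma \ref{hall} gives $n\ge2|w|/d>4$. Hence $\mu_1=n-2\ge2$. For $M\ge2$ we have $\sum_i\lceil\rho_iM\rceil>2M\ge M+2$, so $\mu_M\ge2$. Main Theorem \ref{m2}(2) completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} A.~Aizenbud and N.~Avni, \emph{Representation growth and rational singularities of the moduli space of local systems}, Invent. Math. \textbf{204} (2016), 245--316.

\bibitem{Birch} B.~J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.

\bibitem{CGH} R.~Cluckers, I.~Glazer and Y.~I. Hendel, \emph{A number theoretic characterization of $E$-smooth and (FRS) morphisms: estimates on the number of $\ZZ/p^k\ZZ$-points}, Algebra Number Theory \textbf{17} (2023), 2229--2260.

\bibitem{CMN} R.~Cluckers, M.~Musta\c{t}\u{a} and K.~H. Nguyen, \emph{Igusa's conjecture for exponential sums: optimal estimates for nonrational singularities}, Forum Math. Pi \textbf{7} (2019), e3.

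\bibitem{Deligne} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{Denef} J.~Denef, \emph{On the degree of Igusa's local zeta function}, Amer. J. Math. \textbf{109} (1987), 991--1008.

\bibitem{DW} Y.~Diao and L.~Wurzinger, \emph{Improved bounds in Birch's theorem for forms in many variables}, arXiv:2609.00757.

\bibitem{EMY} L.~Ein, M.~Musta\c{t}\u{a} and T.~Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. \textbf{153} (2003), 519--535.

\bibitem{FY} D.~Flores Galiote and K.~Yeon, \emph{On weighted forms in many variables}, arXiv:2608.28774.

\bibitem{Igusa} J.~Igusa, \emph{Lectures on forms of higher degree}, Tata Institute of Fundamental Research Lectures on Mathematics and Physics, vol.~59, Springer, 1978.

\bibitem{KM} M.~Kato and Y.~Matsumoto, \emph{On the connectivity of the Milnor fiber of a holomorphic function at a critical point}, Manifolds--Tokyo 1973, Univ. Tokyo Press, 1975, 131--136.

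\bibitem{Katz} N.~M. Katz, \emph{Estimates for ``singular'' exponential sums}, Internat. Math. Res. Notices (1999), no.~16, 875--899.

\bibitem{NY} K.~H. Nguyen and T.~Yasuda, \emph{On Igusa's conjectures for weighted homogeneous polynomials with isolated singularities}, arXiv:2610.12222.

\bibitem{Reid} M.~Reid, \emph{Young person's guide to canonical singularities}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 1, Amer. Math. Soc., 1987, 345--414.

\bibitem{Weil} A.~Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. \textbf{113} (1965), 1--87.

\end{thebibliography}
\end{document}
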